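\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\uX}{\underline{X}}
\newcommand{\hq}{/\!/}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\LK}{L_{K(1)}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Integral homology of infinite loop spaces]
{The integral homology of infinite loop spaces at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The mod $p$ homology of an infinite loop space can be read off from the
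Brown--Gitler homology of its spectrum. For $p$ odd we do the same for
integral homology. Two recursions give every page of the Bockstein
spectral sequence, as a Hopf algebra, for every spectrum of finite type.
For a $K(1)$-local spectrum the only input is homotopy with coefficients.
This determines, from $K$-theory, the odd torsion in the stable homology
of $SL$ of any number ring and of $Sp(\Z)$, irregular primes included.
For $SL(\Z)$ and $Sp(\Z)$ the answer is put in closed form at all odd
primes below $2^{31}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$. For each $k\ge 0$ there is a Brown--Gitler spectrum
$B(k)$ and an integral Brown--Gitler spectrum $L(k)$,
\cite{BG,Cohen,GJM}. They are finite $p$-complete spectra, and over the
Steenrod algebra
\[
H^*B(k)=A/A\{\chi(\beta^\epsilon \mathrm P^i): pi+\epsilon>k\},
\qquad
H^*L(k)=A/A\{\beta,\ \chi(\mathrm P^i): pi>k\}.
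\]
They assign to a spectrum $X$ three groups for each $k\geq 1$,
\[
Q_k=L(k)_{2k}X,\qquad M_k=B(k)_{2k}X,\qquad P_k=L(k-1)_{2k-1}X .
\]

Write $\uX$ for the base point component of $\Omega^\infty X$. Its mod $p$
homology is known, \cite{GLM,Goerss}. There are maps $F\colon M_k\to M_{pk}$
and $V\colon M_{pk}\to M_k$ that make $M_*$ the Dieudonn\'e module of the
even part of this Hopf algebra. The rest is exterior with $o_k$ generators
in degree $2k-1$, where $o_k$ is the dimension of the image of a natural map
$B(k-1)_{2k-1}X\to B(k)_{2k-1}X$. We want the integral homology of $\uX$,
so we need all the pages $E^r$ of its Bockstein spectral sequence.

Homology has $\Fp$ coefficients unless others are shown. Spectra are
$p$-complete, and \emph{finite type} means that each homotopy group is
finitely generated over $\Z_p$. Completing a spectrum with finitely
generated homotopy groups does not change $E^r$. We write $\Z/n$ for
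$\Z_p/n$, $G[n]$ for the elements of $G$ killed by $n$, $G^\vee$ for the
Pontryagin dual, and $\ell(G)$ for the length. A group or number indexed by
$k$ is zero when $k$ is not a positive integer.

\begin{thm}\label{main}
There are maps $\lambda\colon L(k)\to B(k)$ and
$\partial\colon B(k)\to\Sigma L(k-1)$, for $k\geq1$, with the following
property. Let $X$ be a spectrum of finite type. Use
$Q_k\xrightarrow{\lambda}M_k\xrightarrow{\partial}P_k$ to define subgroups
of $M_k$ by $Z^1_k=M_k$, $N^1_k=0$, and
\begin{align}
Z_k^{r+1}&=V^{-1}\bigl(Z_{k/p}^{r+1}\bigr)\cap
 \bigl(\partial^{-1}(p^rP_k)+FZ_{k/p}^{r}\bigr),\label{Zrec}\\
N_k^{r+1}&=FN_{k/p}^{r+1}+
 \bigl(\lambda(Q_k[p^r])\cap V^{-1}(N_{k/p}^{r})\bigr).\label{Nrec}
\end{align}
Put $c^r_k=\ell(M_k/Z^r_k)$ and $b^r_k=\ell(N^r_k)$. Then the Hopf algebra
$E^r$ is the tensor product of the evenly graded Hopf algebra with
Dieudonn\'e module $Z^r/N^r$ and an exterior algebra with
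\[
o_k^r=o_k-\bigl(c^r_k-c^r_{k/p}\bigr)-\bigl(b^r_{k-1}-b^r_{(k-1)/p}\bigr)
\]
primitive generators in degree $2k-1$.
\end{thm}

\begin{remark}\label{series}
The Poincar\'e series of $E^r$ is therefore
\[
f_r(t)=\prod_k\bigl(1+t^{2k}+\dots+t^{2k(p-1)}\bigr)^{\ell(Z^r_k/N^r_k)}
\bigl(1+t^{2k-1}\bigr)^{o^r_k}.
\]
The number of summands $\Z/p^r$ in the $n$th integral homology group is the
coefficient of $t^n$ in $(f_r-f_{r+1})/(1+t)$. When $p\nmid k$ we have
$B(k)\simeq L(k)/p$, and the recursions are the usual Bockstein
filtrations. When $p\mid k$, the maps $\lambda$ and $\partial$ come from a
lifting argument, made once for all $X$. We have no general formula for
them, but we can identify them after $K(1)$-localization.
\end{remark}

\begin{thm}\label{local}
Let $X$ be $K(1)$-local of finite type. Up to multiplying maps by units of
$\Z_p$, the data in Theorem \ref{main} are as follows.
\begin{enumerate}
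\item $Q_k\to M_k\to P_k$ is the coefficient sequence
$\pi_{2k}X\to\pi_{2k}(X;\Z/pk)\to\pi_{2k-1}X$.
\item After the Adams periodicity
$\pi_{2k}(X;\Z/pk)\cong\pi_{2pk}(X;\Z/pk)$, the maps $F$ and $V$ are induced
by the inclusion $\Z/pk\to\Z/p^2k$ and the reduction $\Z/p^2k\to\Z/pk$.
\item $o_k$ is the number of cyclic summands of $\pi_{2k-1}X$ not killed by
$k$ plus the number of finite cyclic summands of $\pi_{2k-2}X$ not killed
by $k-1$.
\end{enumerate}
\end{thm}

These two theorems compute $H_*(SL(R);\Z_{(p)})$ from $K$-theory for every
ring $R$ of $S$-integers in a number field, and they do the same for
$Sp(\Z)$. No condition on the odd prime $p$ is needed. Here $SL$ and $Sp$
are the stable groups, so in the second case we get the stable homology of
the moduli stack of principally polarized abelian varieties.

For $R=\Z$ we solve the recursions under a mild hypothesis. Define
differential graded algebras over $\Z_{(p)}$, with subscripts giving
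degrees, by
\[
\mathcal A(k)=\bigl(\Z_{(p)}[y_{2k}]\otimes\Lambda(x_{2k-1}),\ dy=px\bigr),
\qquad
\mathcal B(k)=\bigotimes
\bigl(\Gamma[y_{2k}]\otimes\Lambda(x_{2k+1}),\ dx=p^sy\bigr).
\]
The second has one factor for each cyclic summand $\Z/p^s$ of the finite
group $K_{2k}(\Z)_{(p)}$.

\begin{thm}\label{arith}
Suppose that the class group of $\Q(\zeta_p)$ has no element of order
$p^2$. As graded groups, $H_*(SL(\Z);\Z_{(p)})$ and $H_*(Sp(\Z);\Z_{(p)})$
are the homology of, respectively,
\begin{gather*}
\Lambda(z_5,z_9,z_{13},\dots)\otimes
\bigotimes_{(p-1)\mid k}\mathcal A(k)\otimes
\bigotimes_{p\nmid k}\mathcal B(k),\\
\Z_{(p)}[z_2,z_6,z_{10},\dots]\otimes
\bigotimes_{(p-1)\mid k}\mathcal A(k)\otimes
\bigotimes_{p\nmid k,\ k\ \mathrm{odd}}\mathcal B(k),
\end{gather*}
where $dz_i=0$. In degrees up to $2p-2$ the hypothesis is not needed.
\end{thm}

The hypothesis holds for all $p<2^{31}$, \cite{HHO}, so these formulas give
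all of the odd torsion through degree $2^{32}$. For example,
$K_{22}(\Z)=\Z/691$ puts a summand $\Z/691^{i+1}$ in degree $22\cdot 691^i$
for every $i\geq 0$.

The integral homology of infinite loop spaces has been found one family at
a time. Cartan did the Eilenberg--Mac\,Lane spaces, \cite{Cartan}, May the
free infinite loop spaces, \cite[Part I]{CLM}, and Huebschmann the
$K$-theory spaces of finite fields, \cite{Hue}. Browder, \cite{Browder},
showed how one Bockstein in an $H$-space forces others. The general results
we know that start from an arbitrary spectrum, \cite{GLM,Goerss,KM}, are
for field coefficients. The use of Witt vectors in this subject comes from
\cite{Schoeller,GLM}. The idea of recording an integral lift by subgroups
of a Dieudonn\'e module goes back to Fontaine's Honda systems,
\cite{Fontaine}.

For the arithmetic groups, the rational answer is Borel's, \cite{Borel}.
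Dwyer and Mitchell, \cite{DM}, study the $K$-theory spaces of number rings
and their mod $p$ homology through Iwasawa theory. The $2$-torsion for
$SL(\Z)$ is in \cite{AAMY}. At regular primes the first formula of Theorem
\ref{arith} can be extracted from \cite{DF} and \cite{Hue}, so what is new
there is the irregular case. Feng, Galatius and Venkatesh point out the
difficulty of describing $H_*(Sp(\Z);\Z_p)$ even as a group,
\cite[\S1.1]{FGV}.

We do not treat $p=2$. There the odd degree classes do not split off, and
our proof uses that splitting throughout.

Section \ref{known} collects the results we quote. Section \ref{tools}
computes the homology of a differential Hopf algebra and packs all the
Bocksteins into one homomorphism. Sections \ref{prime}, \ref{divisible} and
\ref{dual} prove the recursions. The last two sections prove Theorems
\ref{local} and \ref{arith}.

\section{What is already known}\label{known}

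Our Hopf algebras are over $\Fp$, connected, of finite type, and
bicommutative. We use the standard facts about them from \cite{MM}. Write
$k=p^nk'$ with $p\nmid k'$. A \emph{Witt vector of weight $k$} in a Hopf
algebra $E$ is a sequence $x=(x_0,\dots,x_n)$ with $x_i$ of degree $2p^ik'$.
These form a group under Witt addition. Let $M_k(E)$ be the subgroup on
which $\Delta x$ is the Witt sum of $x\otimes1$ and $1\otimes x$, with
\[
Fx=(0,x_0^p,\dots,x_n^p),\qquad Vx=(x_0,\dots,x_{n-1}).
\]
Let $O(E)$ be the space of odd degree primitives.

\begin{thm}[{\cite{Schoeller}, see also \cite{Bous96,Goerss}}]
A Hopf algebra $E$ is naturally the tensor product of $\Lambda(O(E))$ and
an evenly graded Hopf algebra, generated by the coordinates of the elements
of $M_*(E)$. The functor $M_*$ is an exact equivalence from evenly graded
Hopf algebras to sequences of finite abelian $p$-groups with maps $F$ and
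$V$ satisfying $FV=VF=p$. In $M_k$, the kernel of $V$ is the space of
primitives of degree $2k$, and the cokernel of $F$ is the space of
indecomposables. The dual Hopf algebra has module $M_*^\vee$, with the
roles of $F$ and $V$ exchanged.
\end{thm}

In particular, if $p\nmid k$ then $M_k$ is the space of primitives and is
killed by $p$. The simple evenly graded Hopf algebras are the
$\Fp[x]/(x^p)$, which explains the series in Remark \ref{series}. We write
$M_k(X)$ and $O_{2k-1}(X)$ for the groups attached to $H_*\uX$, and $\sigma$
for the homology suspension.

\begin{thm}[{\cite{GLM}, \cite[\S11]{Goerss}, \cite[\S29]{Kane}}]\label{glm}
There is a natural isomorphism $M_k(X)\cong B(k)_{2k}X$. In
\[
M_{k-1}(\Sigma^{-1}X)\xrightarrow{\ \sigma\ }O_{2k-1}(X)
\xrightarrow{\ \sigma\ }M_k(\Sigma X)
\]
the first map is onto for $k\ge2$, and the second is injective for $k\ge1$.
\end{thm}

The composite is induced by a map $s\colon B(k-1)\to B(k)$. For $k=1$ we let
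$s\colon S^0\to S^0/p$ be the bottom cell. This is the map in the
definition of $o_k$, so $o_k=\dim O_{2k-1}(X)$.

The spectrum $L(k)$ depends only on $j=\lfloor k/p\rfloor$. It is the
$B_1(j)$ of \cite{GJM}.

\begin{thm}[\cite{GJM}]\label{gjm}
There is a map $L(pj)\to H\Z_p$, an isomorphism on $\pi_0$, such that
$L(pj)_nW\to H_n(W;\Z_p)$ is onto for every CW complex $W$ and every
$n\le 2p(j+1)-1$.
\end{thm}

We need two standard facts about the cohomology modules, \cite{Cohen,GJM}
and \cite[\S2.3]{Schwartz}. If $p\nmid k$, then
$\dim H^*B(k)=2\dim H^*L(k)$. If $k=pl>0$, then the kernels of the
projections $H^*B(k)\to H^*B(k-1)$ and $H^*B(k+1)\to H^*B(k)$ are
$\Sigma^{2k-2l}H^*B(l)$ and $\Sigma^{2k-2l+1}H^*B(l)$.

Call a spectrum \emph{torsion} if all of its homotopy groups are finite.
{\bf Until the end of Section \ref{dual}, $X$ is torsion, and ``natural''
means natural for torsion spectra.} The reduced integral homology groups of
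$\uX$ are then finite $p$-groups.

\begin{lem}\label{yoneda}
Let $k\ge1$.
\begin{enumerate}
\item The functor $B(k)_n$ is projective and injective among additive
functors from torsion spectra to finite abelian $p$-groups. For $W$ a
finite spectrum, a natural homomorphism between $B(k)_n$ and $W_n$, in
either direction, comes from a unique map of spectra.
\item A self-map of $B(k)$ that is nonzero on $H_0$ or on $H_1$ is an
equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ and $I$ be Spanier--Whitehead and Brown--Comenetz duality. We have
$B(k)_nX=[\Sigma^nDB(k),X]$ and $(B(k)_nX)^\vee=[X,\Sigma^nIB(k)]$. Both
representing spectra are torsion, so (1) is Yoneda's lemma. For (2), the
Bockstein $H_1\to H_0$ is an isomorphism of groups of order $p$, and
$H^*B(k)$ is finite and generated by $H^0$.
\end{proof}

\begin{lem}\label{cofibres}
If $k=pl>0$, the cofibres of $s\colon B(k-1)\to B(k)$ and
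$s\colon B(k)\to B(k+1)$ are $\Sigma^{2k-2l}B(l)$ and $\Sigma^{2k-2l+1}B(l)$.
\end{lem}

\begin{proof}
The maps $s$ are nonzero on $H_0$, because $\sigma$ is an isomorphism on the
bottom homology of an Eilenberg--Mac\,Lane space. So the cofibres have the
cohomology of the spectra named. These modules are cyclic, and it is enough
to find comparison maps that are nonzero on the bottom cell.

Suspensions are primitive, so $Vs=0$, and $V$ factors through the first
cofibre. It is nonzero on the bottom cell because $V\ne0$ on
$M_k(\Sigma^{2l}H\Fp)$. Suspension kills products, so $sF=0$, and $F$ lifts
to the fibre of the second map. The bottom homotopy group of this fibre is
$\Z/p$. The lift is nonzero there because $F\neq0$ on $M_l(S^{2l})$.
\end{proof}

\section{Hopf algebras, Witt vectors, and Bocksteins}\label{tools}

Let $E$ be a Hopf algebra with a differential $d$ of degree $-1$. Write
$M=M_*(E)$ and $O=O(E)$. For a Witt vector $x=(x_0,\dots,x_n)$ of weight
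$k$, put
\[
d'x=\sum_i x_i^{p^{n-i}-1}dx_i,\qquad
\nu x=\sum_i x_i^{p^{n+1-i}-1}dx_i .
\]
These are cycles of degrees $2k-1$ and $2pk-1$. We have $d'F=0$ and
\begin{equation}\label{dprime}
d'x=dx_n+\nu Vx .
\end{equation}
Over the integers, $d'x$ is $p^{-n}$ times the differential of the ghost
component $\sum p^ix_i^{p^{n-i}}$. So $d'$ is additive, and it maps $M_k$ to
$O_{2k-1}$. Applying $d'$ to $(x,0)+(y,0)$ shows that $\nu$ is additive
modulo boundaries. Hence $[\nu y]\in HE$ is primitive for $y\in M$.

Let $Z\subset M$ consist of the $m$ with $d'V^im=0$ for all $i\ge0$. By
\eqref{dprime}, these are the elements all of whose coordinates are cycles.
Let $N\subset Z$ be the Dieudonn\'e submodule generated by the even
primitives $dO$. Put $c_k=\ell(M_k/Z_k)$ and $b_k=\ell(N_k)$.

The same definitions work for the dual $E^*$, where $d$ has degree $+1$. By
\eqref{dprime}, the map $d'$ for either of $E$ and $E^*$ is dual to the
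restriction of $d$ to the odd primitives of the other. Therefore
\begin{equation}\label{perp}
Z(E^*)=N(E)^\perp,\qquad N(E^*)=Z(E)^\perp .
\end{equation}

\begin{prop}\label{dha}
\begin{enumerate}
\item $M_*(HE)=Z/N$, and
\[
\dim O_{2k-1}(HE)=\dim O_{2k-1}-(c_k-c_{k/p})-(b_{k-1}-b_{(k-1)/p}).
\]
\item Let $z\in O_{2k-1}$ be a cycle and let $y\in M_{k/p}$. Then $z+\nu y$
is a boundary if and only if there is an $m\in M_k$ with $d'm=z$ and
$Vm+y\in Z$.
\item If $k\not\equiv1\pmod p$, every element of $O_{2k-1}(HE)$ is of the
form $[z+\nu y]$. If $k\equiv 1$, the elements $[z]$ are exactly those that
annihilate all the classes $[\nu y^*]$ of $HE^*$.
\end{enumerate}
The same is true for $E^*$, with $2k+1$, $k+1$ and $k\equiv-1$ in place of
$2k-1$, $k-1$ and $k\equiv1$.
\end{prop}

\begin{proof}
We prove the two versions together. Let $\bN\subset\bZ\subset\bM$ be the
even Hopf algebras that correspond to $N\subset Z\subset M$. Split
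$O=O'\oplus O^\circ\oplus O''$, where $O'=d'M$ and $O'\oplus O^\circ$ is the
space of cycles. We have differential sub-Hopf algebras
\[
E_1=\bN\otimes\Lambda(O'')\ \subset\
E_2=\bZ\otimes\Lambda(O^\circ\oplus O'')\ \subset\ E .
\]

We first bound $HE$ from above. The algebra $E_1$ is a Koszul complex, with
homology $\Tor^{\Sym(dO)}(\bN,\Fp)$. The Hopf kernel $J$ of the surjection
$\Sym(dO)\to\bN$ is polynomial. So $HE_1=\Tor^J(\Fp,\Fp)$ is exterior, on
generators one degree above those of $J$. A polynomial Hopf algebra has
$\ell(M_k)-\ell(M_{k/p})$ generators in degree $2k$. Hence $HE_1$ has
\[
\dim O''_{2k-1}-(b_{k-1}-b_{(k-1)/p})
\]
generators in degree $2k-1$. By \eqref{perp}, $E\hq E_2$ is dual to a Koszul
complex of the same kind. Its homology has the size of an exterior algebra
with $\dim O'_{2k-1}-(c_k-c_{k/p})$ generators in degree $2k-1$. The
differential on $E_2\hq E_1=\bZ\hq\bN\otimes\Lambda(O^\circ)$ is zero.

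A Hopf algebra is free over any sub-Hopf algebra. So filtering $E$ by
$E_2\cdot E_{\le i}$, where $E_{\le i}$ is the part of degree at most $i$,
gives a spectral sequence from $HE_2\otimes H(E\hq E_2)$ to $HE$. The same
works for $E_1\subset E_2$. It follows that the Poincar\'e series of $HE$ is
at most the one predicted by (1).

Next, the differential on
$E\hq E_1=\bM\hq\bN\otimes\Lambda(O'\oplus O^\circ)$ raises exterior degree
by one. Its homology in exterior degree zero is the sub-Hopf algebra of
cycles in $\bM\hq\bN$, which is $\bZ\hq\bN$. This shows that
$\bZ\hq\bN\to HE$ is injective. It also shows that
\begin{equation}\label{cycles}
\text{the image in $\bM\hq\bN$ of any cycle of $E$ lies in $\bZ\hq\bN$.}
\end{equation}

Now we prove (2). Given $m$, \eqref{dprime} shows that $z+\nu y$ is
homologous to $\nu(Vm+y)=0$. Conversely, suppose that $z+\nu y=de$. Adjoin a
polynomial generator $x$ of degree $2k$ to $E$. Choose its coproduct so that
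$\tilde m=(y,x)$ lies in $M_k(E[x])$, and set $dx=-z-\nu y$. Then
$d'\tilde m=-z$ is a primitive cycle, so $E[x]$ is a differential Hopf
algebra. The cycle $x+e$ maps to $x$ in $E[x]\hq E=\Fp[x]$. By
\eqref{cycles} for $E[x]$, the module $Z(E[x])$ maps onto $M_*(\Fp[x])$. So
$\tilde m+m\in Z(E[x])$ for some $m\in M_k$. This $m$ is the one we need.

By (2), there is an exact sequence
\[
0\to M_k/Z_k\xrightarrow{(d',-V)}
(O'\oplus O^\circ)_{2k-1}\oplus M_{k/p}/Z_{k/p}
\longrightarrow O_{2k-1}(HE).
\]
If $k\not\equiv 1$, or if $k=1$, then $b_{k-1}=\dim O''_{2k-1}$ and
$b_{(k-1)/p}=0$. So the image of the last map has the dimension claimed in
(1). For the remaining $k$ we have $k-1\not\equiv-1$, since $p\mid k-1$, and
the same argument for $E^*$ gives the same lower bound. Thus every exponent
in the Poincar\'e series of $HE$ is at least as large as predicted. The
upper bound forces equality. This proves (1) and the first part of (3).

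Finally, let $k\equiv1$. The classes $[z]$ form a copy of $O^\circ_{2k-1}$,
and they annihilate the decomposable elements $\nu y^*$. We have
$[d'm^*]=[\nu Vm^*]$. So, modulo the classes $[\nu y^*]$, the odd primitives
of $HE^*$ in this degree are spanned by $O^\circ(E^*)$. That space has the
same dimension as $O^\circ$, which proves the rest of (3).
\end{proof}

Apply this to the pages of the Bockstein spectral sequence of $\uX$, writing
$d'_r$ and $\nu_r$ for the operations on $E^r$. We get submodules
$N^r\subset Z^r\subset M_*(X)$ with $M_*(E^r)=Z^r/N^r$. The elements of $Z^r$
are those whose coordinates all survive to $E^r$. Summing (1) over the
pages gives the formula for $o^r_k$. {\bf From here on $Z^r$ and $N^r$ mean
these submodules, and our job is to prove \eqref{Zrec} and \eqref{Nrec}.}

To do so we realize the ghost component as a homology class. This needs
Pontryagin powers, due in cohomology to Thomas, \cite{Thomas}. Let $C$ be an
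$E_\infty$ algebra over $\Z_{(p)}$, such as the chains or the cochains on
$\uX$. Let $R_a$ be the even part of $H_*(C;\Z/p^a)$. We have the reduction
$\rho\colon R_{a+1}\to R_a$, the map $\tau\colon R_a\to R_{a+1}$ induced by
$p$, and the integral Bockstein $\beta\colon R_a\to H_*(C)$. They satisfy
$\rho\tau=\tau\rho=p$, $x\cdot\tau y=\tau(\rho x\cdot y)$, $\beta\tau=\beta$
and $\beta\rho=p\beta$.

\begin{lem}\label{pont}
There are natural maps $\wp\colon R_a\to R_{a+1}$, defined on homogeneous
elements and multiplying degrees by $p$, with
\begin{gather*}
\rho\wp x=x^p,\qquad \wp\rho x=x^p,\qquad
\wp\tau x=p^{p-1}\tau\wp x,\qquad \wp(xy)=\wp x\cdot\wp y,\\
\wp(x+y)=\wp x+\wp y+\tau\sum_{0<i<p}\tfrac1p\tbinom pi x^iy^{p-i},\qquad
\beta\wp x\equiv x^{p-1}\beta x \pmod p .
\end{gather*}
\end{lem}

\begin{proof}
A class in $R_a$ of degree $2l$ is a map to $C$ from the complex $K$ with
basis $e,e'$ and $de=p^ae'$. Compare the free $E_\infty$ algebra on $K$ with
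the strictly commutative algebra $\Z_{(p)}[e]\otimes\Lambda(e')$. They agree
in weights below $p$. In weight $p$, the mod $p$ homology of the first has
basis $e^p$, $e^{p-1}e'$, the $\beta^\epsilon Q^ie'$ for $i\ge l$, and the
$\beta^\epsilon Q^ie$ for $i>l$, \cite{May}. So the comparison map is split
onto in weight $p$. The complement is a sum of complexes $\Sigma^t\Z/p$ with
$t=2pl-2$ or $t\ge2pl+2$.

The comparison is therefore an isomorphism in degree $2pl$, with any
coefficients. We let $\wp$ correspond to $e^p$. The formulas with $\rho$ and
$\tau$ and the sum formula hold in the strict algebras, so they hold in
general. The last formula could only be off by a multiple of $Q^le'$. That
multiple is zero, because $\beta Q^le'\ne0$.

The product formula lives in degree $n=2p(l+l')$ of the tensor product of
two such weight $p$ complexes. There the complement of the strict part is a
sum of complexes $\Sigma^t\Z/p$ with $t\neq n-1$. On it, reduction mod $p$
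is injective in degree $n$. The formula holds in the strict algebra and it
holds mod $p$, so it holds.
\end{proof}

Fix $k$ and write $H=H_{2k-1}(\uX;\Z)$. For $z\in H$, let $\bar z$ be its
mod $p$ reduction and $[z]_r$ its class in $E^r$. The $[z]_r$ are the
infinite cycles, and $[z]_r=0$ exactly when $z\in pH+H[p^{r-1}]$.

\begin{prop}\label{ghost}
There is a natural homomorphism $u\colon M_k\to H$, equal to $\beta$ if
$p\nmid k$, with the following properties.
\begin{enumerate}
\item If $m\in Z^r_k$, then $u(m)=p^{r-1}z$ with $[z]_r=d'_rm$.
\item $m\in Z^{r+1}_k$ if and only if $Vm\in Z^{r+1}_{k/p}$ and
$u(m)\in p^rH$.
\item If $y\in Z^r$, then $Fy\in Z^{r+1}$ and $d'_{r+1}Fy=[\nu_ry]$.
\end{enumerate}
\end{prop}

\begin{proof}
For a Witt vector $x$ in $R_1$, put
\[
w(x)=\sum_i\tau^i\wp^{n-i}x_i\in R_{n+1},\qquad u=\beta w .
\]
We must show that $w(x+y)=w(x)+w(y)$. Let $S_0$ be the graded polynomial
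ring over $\Z$ on symbols for the coordinates of $x$ and $y$. Let
$S_n\subset S_0$ be the subring spanned by the $p^i\mu^{p^{n-i}}$, for
monomials $\mu$ and $0\le i\le n$. By the formulas for $\rho$, $\tau$ and
products,
\[
\phi_n\bigl(p^i\mu^{p^{n-i}}\bigr)=\tau^i\wp^{n-i}\mu(x,y)
\]
defines a ring homomorphism $S_n\to R_{n+1}$, and
$\phi_{n+1}(pf)=\tau\phi_n(f)$. For homogeneous $f\in S_n$ we also have
$\phi_{n+1}(f^p)=\wp\phi_n(f)$. Indeed, this holds on the spanning set by
the formula for $\wp\tau$, and it passes to sums by the sum formula. So the
displayed equation is true for every homogeneous polynomial $\mu$. Now apply
$\phi_n$ to the identity of ghost components that defines Witt addition.

If $m=(x_0,\dots,x_n)\in Z^r$, each $x_i$ lifts to some $\tilde x_i\in R_r$.
The class $\tilde w=\sum\tau^i\wp^{n-i}\tilde x_i\in R_{n+r}$ reduces to
$w(m)$, so $u(m)=p^{r-1}\beta\tilde w$. By Lemma \ref{pont},
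$\beta\tilde w\equiv\sum x_i^{p^{n-i}-1}\beta\tilde x_i$ mod $p$. This
represents $d'_rm$, proving (1). Thus, for $m\in Z^r$, we have $d'_rm=0$
exactly when $u(m)\in p^rH$. Induction on $r$ gives (2). The same lemma
gives Browder's formula $d^{r+1}(x^p)=[x^{p-1}d^rx]$. Substituting it in the
definition of $d'_{r+1}Fy$ gives (3).
\end{proof}

Let $U\subset H$ be the subgroup of those $z$ for which $\bar z$ is
primitive. It contains $pH$.

\begin{lem}\label{old}
If $z\in H$ and $[z]_r$ is primitive, then
$p^{r-1}z\in p^{r-1}U+uF(M_{k/p})$.
\end{lem}

\begin{proof}
This is clear for $r=1$. For $r\ge2$ we show by induction that
\[
[z]_r=[z_1]_r+d'_rFy,\qquad z_1\in U,\quad y\in Z^{r-1}_{k/p}.
\]
The lemma then follows from Proposition \ref{ghost}(1).

In cohomology, $[\nu_{r-1}y^*]=d'_rFy^*$ is a boundary plus a decomposable,
by \eqref{dprime}. So the primitive cycle $[z]_r$ annihilates it. For every
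$k$, Proposition \ref{dha}(3) now gives $[z]_r=[\zeta]+d'_rFy$, with $\zeta$
a primitive cycle in $E^{r-1}$. The class $d'_rFy$ is an infinite cycle, so
$\zeta$ is one too. If $r=2$ we are done. Otherwise
$\zeta=[z_1]_{r-1}+d'_{r-1}Fy'$ by induction. By \eqref{dprime}, the class
of the last term in $E^r$ is $[\nu_{r-1}VFy']=d'_rF(VFy')$, which has the
required form.
\end{proof}

One more observation will be used several times. {\bf A natural
homomorphism from an additive functor of $X$ to $H_n(\uX;\Z)$ takes
primitive values}, that is, values killed by the reduced diagonal to
$\uX\wedge\uX$. To see this, apply it to the diagonal $X\to X\vee X$, which
is the sum of the two inclusions. In cohomology the same holds for the
coproduct.

\section{$Z^r_k$ for $p\nmid k$}\label{prime}

Fix $j\geq0$ and write $L=L(pj)$. We begin by mapping integral homology to
$L$-homology.

\begin{lem}\label{q}
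For $1\le n\le 2pj+2p-3$ there are natural homomorphisms
$q\colon H_n(\uX;\Z)\to L_nX$. They commute with $\sigma$, vanish on the
kernel of $\sigma$, and are isomorphisms for $X=\Sigma^nH\Fp$.
\end{lem}

\begin{proof}
Let $I_n=\Omega^\infty\Sigma^nIL$ and $e=2pj+2p-2$. By Theorem \ref{gjm},
the map $K(\Z/p^\infty,e+1)\to I_{e+1}$ is injective on homotopy classes of
maps from any space. So the map from its fibre is null. It follows that
$K(\Z/p^\infty,e)\to I_e$ has a retraction. For $n<e$, looping gives
retractions $I_n\to K(\Z/p^\infty,n)$ that are loop maps. They induce
homomorphisms
\[
(L_nX)^\vee=[X,\Sigma^nIL]\longrightarrow H^n(\uX;\Z/p^\infty),
\]
whose values are cohomology suspensions. Let $q$ be the dual.
\end{proof}

For the rest of this section $pj<k<pj+p$, so that $L(k)=L(k-1)=L$. Define
\[
\partial=qu\colon M_k\to P_k .
\]
By Lemma \ref{yoneda} this comes from a map $B(k)\to\Sigma L$. That map is
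killed by $p$, so it lifts to $B(k)\to L/p$. Taking $X=\Sigma^{2k-1}H\Fp$
shows that the lift is nonzero on $H_1$, and hence on $H_0$. It is then onto
in cohomology, and an equivalence by counting dimensions. So
$B(k)\simeq L/p$, and $\partial$ is the Bockstein. In particular
$\partial M_k=P_k[p]$.

\begin{lem}\label{qinj}
If $z\in U$ and $q(z)\in pP_k$, then $z\in pH$.
\end{lem}

\begin{proof}
There are two natural maps $U/pH\to B(k)_{2k-1}X$. One is $\sigma$, which is
injective by Theorem \ref{glm}. The other is $q$ followed by the inclusion
$P_k/p\subset(L/p)_{2k-1}X$. The target is an injective functor, so the
second map is the first followed by a self-map of $B(k)$. Taking
$X=\Sigma^{2k-1}H\Fp$ shows that this self-map is nonzero on $H_0$. So it is
an equivalence, and the second map is injective too.
\end{proof}

\begin{prop}\label{Zprime}
For $r\ge0$ we have $P_k[p^r]=q(U[p^r])$ and
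$Z_k^{r+1}=\partial^{-1}(p^rP_k)$.
\end{prop}

\begin{proof}
Both statements are trivial for $r=0$. Assume them for $r-1$. For
$m\in Z^r_k$, Proposition \ref{ghost} and Lemma \ref{old} let us write
$u(m)=p^{r-1}z$ with $z\in U$. Since $pm=0$, we have $p^rz=0$.

Let $t\in P_k[p^r]$. Then $p^{r-1}t=\partial m$ for some $m$, and
$m\in Z^r_k$ by induction. With $z$ as above, $t-q(z)$ is in
$P_k[p^{r-1}]=q(U[p^{r-1}])$. This proves the first statement.

Suppose that $\partial m\in p^rP_k$. Then $m\in Z^r_k$, and with $z$ as
above $q(z)\in pP_k+P_k[p^{r-1}]$. After changing $z$ by an element of
$U[p^{r-1}]$ we have $q(z)\in pP_k$. So $z\in pH$ by Lemma \ref{qinj}, and
$m\in Z^{r+1}_k$. The other inclusion follows from Proposition
\ref{ghost}(2).
\end{proof}

This is \eqref{Zrec} for $p\nmid k$. It also shows that $q$ is onto in
degree $2pj+1$, which lets us build maps in the other direction.

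\begin{lem}\label{h}
For $n\ge2pj+2$ there are natural homomorphisms
$h\colon L_nX\to H_n(\uX;\Z)$. They commute with $\sigma$, take values in
the image of $\sigma$, and are isomorphisms for $X=\Sigma^nH\Fp$.
\end{lem}

\begin{proof}
Let $e=2pj+1$ and $W=\Sigma^eDL$, so that $L_eX=[W,X]$. The preimages under
$q$ of the canonical maps $W\to W/p^a$ form an inverse system of nonempty
finite sets. Choose a compatible family $\xi_a$ in them. A map
$f\colon W\to X$ extends over $W/p^a$ for large $a$. Two extensions agree
after $a$ is increased, since $[\Sigma W,X]$ is finite. So $h'(f)=f_*\xi_a$
is a well defined natural section of $q$, as a map of sets.

By naturality for $X\vee X$, the element $h'(f+g)-h'(f)-h'(g)$ comes from
the summand $H_e(\uX\wedge\uX;\Z)$ of $H_e(\uX\times\uX;\Z)$ under the loop
product. Such elements are killed by $\sigma$. So $h=\sigma^{n-e}h'$ is
additive, and it has the other properties by construction.
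\end{proof}

The values of $h$ are primitive, so we can define
\[
\lambda\colon Q_k\to M_k,\qquad \lambda(t)=\overline{h(t)} .
\]
It comes from a map $L\to B(k)$ that is nonzero on $H_0$ and killed by $p$.
An extension $L/p\to B(k)$ is an equivalence by Lemma \ref{yoneda}(2). So the
kernel of $\lambda$ is $pQ_k$. We have $\partial\lambda=0$, because $h(t)$ is
integral. Since $|M_k|=|Q_k/p|\cdot|P_k[p]|$, we get an exact sequence
\begin{equation}\label{ses}
0\to Q_k/p\xrightarrow{\ \lambda\ }M_k\xrightarrow{\ \partial\ }P_k[p]\to0
\qquad(p\nmid k).
\end{equation}

\section{$Z^r_k$ for $p\mid k$}\label{divisible}

Let $k=pl$ and $L=L(k-1)$. The degree $2k-1$ is outside the range of $q$,
but we do have $h\colon P_k\to H$. Note that $P_k(X)=Q_{k-1}(\Sigma^{-1}X)$.
In this section $\lambda$ means the map $P_k\to M_{k-1}(\Sigma^{-1}X)$ of
\eqref{ses}, so that $\overline{h(t)}=\sigma\lambda t$.

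\begin{lem}\label{Uh}
$U=h(P_k)+pH$.
\end{lem}

\begin{proof}
Let $z\in U$. By Theorem \ref{glm}, $\bar z=\sigma m$ with
$m\in M_{k-1}(\Sigma^{-1}X)$. Since $\beta\bar z=0$, we have
$\sigma\beta m=0$. By Lemma \ref{q}, $\partial m=q\beta m=0$. So
$m=\lambda t$ by \eqref{ses}, and $\bar z=\overline{h(t)}$.
\end{proof}

\begin{prop}\label{lift}
There is a map $\partial\colon B(k)\to\Sigma L$ with $u=h\partial$.
\end{prop}

\begin{proof}
Let $G\subset H$ be the group of primitives. It contains the images of $u$
and $h$. If $p^{r-1}z\in G$, then $p^{r-1}$ kills the reduced diagonal of
$z$, so $[z]_r$ is primitive. Lemmas \ref{old} and \ref{Uh} give
\[
G\cap p^{r-1}H\subset h(P_k)+uF(M_l)+(G\cap p^rH).
\]
Since $H$ is finite, $G=h(P_k)+uF(M_l)$.

Apply this to $u(\iota)$, where $\iota\in M_k(\Sigma^{2k}DB(k))$ is the
universal element. We get natural maps $\alpha\colon M_k\to P_k$ and
$\phi\colon M_k\to M_l$ with
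\[
u=h\alpha+uF\phi .
\]
For $X=\Sigma^{2k}H\Fp$ we have $M_l=0$. So the self-map $F\phi$ of $B(k)$
is zero on $H_0$, and $1-F\phi$ is an equivalence. Put
$\partial=\alpha(1-F\phi)^{-1}$.
\end{proof}

We still have to decide when $h(t)$ is divisible by $p^r$. The case $r=1$
comes from Lemma \ref{cofibres}, and the rest is algebra.

\begin{lem}\label{first}
$h^{-1}(pH)=pP_k+\partial F(M_l)$.
\end{lem}

\begin{proof}
We have $h\partial F(M_l)=uF(M_l)\subset pH$, since $FM_l\subset Z^2_k$. For
the other inclusion, Lemma \ref{cofibres} gives a natural exact sequence
\[
M_l(X)\xrightarrow{\ \delta\ }M_{k-1}(\Sigma^{-1}X)
\xrightarrow{\ \sigma^2\ }M_k(\Sigma X).
\]
Since $\sigma\lambda\partial F=0$ and $M_l$ is projective,
$\lambda\partial F=\delta\theta$ for some self-map $\theta$ of $B(l)$.

We claim that $\theta$ is an equivalence. Take $X=\Sigma^{2l-1}S^0/p$. Its
identity map is killed by $p$, and the even part of $H_*\uX$ is polynomial.
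So $FV=0$ with $F$ injective, which gives $V=0$. The group $M_l=\Z/p$ is
generated by a class $y$ that is not in $Z^2$. By Proposition \ref{dha}(2),
$[\nu_1y]\ne0$ in $E^2$. By Proposition \ref{ghost}, $uFy\ne0$, so
$\partial Fy\ne0$. Here $pP_k=0$, so $\lambda$ is injective, and
$\theta y\neq0$. The map $X\to\Sigma^{2l}H\Fp$ is an isomorphism on $M_l$.
So $\theta$ is nonzero on $H_0$, which proves the claim.

Now let $X$ be arbitrary and suppose that $h(t)\in pH$. Then
$\sigma\lambda t=0$, so $\lambda t$ is in
$\delta(M_l)=\lambda\partial F(M_l)$. The kernel of $\lambda$ is $pP_k$, so
we are done.
\end{proof}

\begin{prop}\label{all}
For $r\ge1$, $\ h^{-1}(p^rH)=p^rP_k+\partial F(Z^r_l)$.
\end{prop}

\begin{proof}
Call the right side $G_r$. It is contained in the left side by Proposition
\ref{ghost}. We have $pZ^{r-1}=FVZ^{r-1}\subset Z^r$, so
$pG_{r-1}\subset G_r$.

Let $r\ge2$ and $h(a)\in p^rH$. By induction, $a=p^{r-1}t+\partial Fy$ with
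$y\in Z^{r-1}_l$. By Proposition \ref{ghost}, the condition on $a$ says that
\[
[h(t)]_{r-1}+\nu_{r-1}y
\]
is a boundary in $E^{r-1}$. Proposition \ref{dha}(2) gives an
$m\in Z^{r-1}_k$ with
\[
d'_{r-1}m=[h(t)]_{r-1},\qquad Vm+y\in Z^r_l .
\]
The first equation says that $h(\partial m-p^{r-2}t)\in p^{r-1}H$. So
$\partial m-p^{r-2}t\in G_{r-1}$ by induction. Multiplying by $p=FV$ gives
$p^{r-1}t\equiv\partial FVm$ modulo $G_r$. Therefore
$a\equiv\partial F(Vm+y)\equiv0$ modulo $G_r$.
\end{proof}

Propositions \ref{ghost}(2), \ref{lift} and \ref{all} together are
\eqref{Zrec} for $p\mid k$.

\section{$N^r_k$}\label{dual}

Section \ref{tools} applies equally to the Bockstein spectral sequence in
cohomology. There the Dieudonn\'e module is $M^\vee$, with Frobenius
$V^\vee$ and Verschiebung $F^\vee$. By \eqref{perp}, the elements that
survive to the $r$th page form $(N^r)^\perp$. We repeat the last two
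sections with the following replacements.
\[
\begin{array}{c|c}
\text{homology}&\text{cohomology}\\ \hline
H_{2k-1}(\uX;\Z)&H^{2k+1}(\uX;\Z)=H_{2k}(\uX;\Z)^\vee\\
P_k&Q_k^\vee\\
q,\quad h&h^\vee,\quad q^\vee\\
\partial,\quad\lambda&\lambda^\vee,\quad\partial^\vee\\
M_{k-1}(\Sigma^{-1}X),\quad M_k(\Sigma X)&
M_{k+1}(\Sigma X)^\vee,\quad M_k(\Sigma^{-1}X)^\vee
\end{array}
\]
The two statements about $\sigma$ in Theorem \ref{glm} are exchanged by this
duality. So are Lemmas \ref{q} and \ref{h}. Lemma \ref{yoneda} and the
sequence \eqref{ses} are self-dual. For $p\nmid k$, the definitions show
that $h^\vee\beta$ is $\lambda^\vee$ and that the reduction of $q^\vee$ is
$\partial^\vee$, up to units. What remains is to supply the test spectra.

Suppose that $p\nmid k$. In Lemma \ref{qinj} we use the inclusion
$\partial^\vee\colon Q_k^\vee/p\to M_k(\Sigma^{-1}X)^\vee$, and we test on
$X=\Sigma^{2k}H\Fp$. This shows that the self-map of $B(k)$ is nonzero on
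$H_1$, which is enough. Proposition \ref{Zprime} uses only that lemma,
Section \ref{tools}, and the equality
$\lambda^\vee(M_k^\vee)=Q_k^\vee[p]$ from \eqref{ses}.

Suppose that $k=pl$. Now $L=L(k)=L(k+1)$. Lemma \ref{Uh} needs $h^\vee$ to
vanish on the kernel of the cohomology suspension. This holds because, in
degree $2k+2$, the values of $h$ are suspensions. In Proposition \ref{lift}
the universal example is $\Sigma^{2k}IB(k)$, and the test spectrum is
unchanged. It produces a map $\lambda\colon L(k)\to B(k)$ with
$u=q^\vee\lambda^\vee$, and this is our definition of $\lambda$ for
$p\mid k$. In Lemma \ref{first} we use the second cofibre of Lemma
\ref{cofibres}, and we test on $X=\Sigma^{2l}H\Fp$. Its identity map is
killed by $p$, the even part of $H^*\uX$ is polynomial, and the fundamental
class has nonzero Bockstein. Those are the three properties the argument
used. Proposition \ref{all} needs nothing further.

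In both cases we get
\[
(N_k^{r+1})^\perp=(F^\vee)^{-1}\bigl((N_{k/p}^{r+1})^\perp\bigr)\cap
\Bigl((\lambda^\vee)^{-1}(p^rQ_k^\vee)+V^\vee\bigl((N^r_{k/p})^\perp\bigr)\Bigr).
\]
Taking annihilators gives \eqref{Nrec}. This proves Theorem \ref{main} for
torsion spectra.

Now let $X$ be any spectrum of finite type. The spectra $X/p^a$ are torsion.
The map from $M_k(X)$ to the tower $\{M_k(X/p^a)\}$ is a pro-isomorphism,
and by Theorem \ref{glm} so is the one for $O_{2k-1}$. Hence, in each
degree, $H_*\uX$ is the inverse limit of the $H_*(\underline{X/p^a})$.
Inverse limits of finite groups are exact, so the same is true of $E^r$,
$Z^r$ and $N^r$. The groups $P_k$ and $Q_k$ are also the limits of those for
$X/p^a$. The kernels, images, sums and intersections in \eqref{Zrec} and
\eqref{Nrec} commute with these limits. This finishes the proof of Theorem
\ref{main}.

\section{$K(1)$-local spectra}

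If $X$ is $K(1)$-local and $W$ is finite, then $W\wedge X$ depends only on
$\LK W$. So to prove Theorem \ref{local} we identify our finite spectra and
maps after localization.

Let $a$ be an integer that generates $(\Z/p^2)^\times$. Then $\LK W$ is the
fibre of $\psi^a-1$ on $KU\wedge W$, \cite{Bous79}. Suppose that $KU_1W=0$
and that $KU_0W$ is cyclic with $\psi^a=1$. Then
\[
\pi_0\LK W=\pi_{-1}\LK W=KU_0W,\qquad \pi_1\LK W=0 .
\]
A generator of $\pi_0$ gives a local equivalence from a sphere or a Moore
spectrum. These homotopy groups also show two things about local maps.
Those between two such spectra are determined by $KU_0$. Those from
$S^0/p^n$ to $S^1$ are the multiples of the pinch map.

We have $KU_{2k}B(k)=M_k(H_*BU)$. The Hopf algebra $H_*BU$ and its dual are
polynomial, with one generator in each even degree. So $F$ is injective, $V$
is onto, and $M_k/p=M_k/FM_{k/p}=\Z/p$. Thus $M_k=\Z/pk$. The homology of
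the infinite unitary group is exterior, so $KU_1B(k)=0$. The operation
$\psi^a$ is $a^i$ on $H_{2i}BU$. On Witt vectors of weight $k=p^nk'$ it is
therefore the Teichm\"uller lift of $a^{k'}$, which is $a^k$ mod $pk$. So
$\psi^a=1$ on $KU_0B(k)$, and
\[
\LK B(k)\simeq \LK(S^0/pk).
\]
Since $L(pj)/p\simeq B(pj+1)$, we get $KU_0L(pj)=\Z_p$ and $KU_1L(pj)=0$.
The bottom cell is rationally nontrivial, so $\psi^a=1$ here too. Hence
$\LK L(k)\simeq\LK S^0$.

The same criterion applies to $\Sigma^{2(p-1)k}S^0/pk$, and this is Adams
periodicity. On $KU$-homology $F$ is injective and $V$ is onto. This proves
(2).

The maps $\lambda$ and $\partial$ are now multiples of the bottom cell and of
the pinch map. We check that the multiples are units. For $X=KU/p$ we have
$M_k=\Z/p$, $F=0$ and $P_k=0$. So $Z^r=M$ for all $r$. Since $\uX$ is
rationally trivial, $N^r_k=M_k$ for large $r$. By \eqref{Nrec},
$\lambda\ne0$. For $X=\Sigma^{-1}KU/p$ we have $M_k=P_k=\Z/p$, $V=0$ and
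$Q_k=0$. So $N^r=0$, and $Z^r_k=0$ for large $r$. By \eqref{Zrec},
$\partial\neq0$. This proves (1).

Part (3) is clear for $k=1$. The homology of the unitary group has one
generator in each odd degree, so for $k\geq2$ the image of $s$ on $KU_0$ has
order $p$. Up to a unit, $s$ therefore induces
\[
\pi_{2k-1}(X;\Z/p(k-1))\to\pi_{2k-1}(X;\Z/p)\to\pi_{2k-1}(X;\Z/pk).
\]
The image of the first map contains $\pi_{2k-1}X/p$, with quotient
$(k-1)\cdot(\pi_{2k-2}X)[p(k-1)]$. The kernel of the second is the kernel of
$k\colon\pi_{2k-1}X/p\to\pi_{2k-1}X/pk$. Counting dimensions gives (3).

\section{$H_*(SL(\Z))$ and $H_*(Sp(\Z))$}

Let $R$ be a ring of $S$-integers in a number field, and let
$X=\LK K(R[1/p])$. By the Quillen--Lichtenbaum conjecture, now a theorem of
Rost and Voevodsky, $K_n(R)\otimes\Z_p\to\pi_nX$ is an isomorphism for
$n\ge2$; see \cite{Thomason} and \cite[Chapter VI]{Weibel}. These groups are
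finitely generated, and mod $p$ homotopy is periodic, so $X$ has finite
type. By \cite{BMS}, $BSL(R)^+$ is the universal cover of $BGL(R)^+$. So
\[
\uX\simeq (BSL(R)^+)^\wedge_p\times B\pi_1X .
\]
Theorems \ref{main} and \ref{local} give the series $f_r$ for $\uX$.
Dividing by the series for $B\pi_1X$ gives those for $SL(R)$.

For $Sp(\Z)$ we use Karoubi's theorem in the form given in
\cite[\S\S1 and 3]{FGV}. After $p$-completion, and in positive degrees, the
map $KSp(\Z)\to K(\Z)\times ku$ is an isomorphism on $\pi_n$ for
$n\equiv2,3\pmod 4$, and the other groups $KSp_n(\Z)$ vanish. The map to
$X'=\LK KSp(\Z)$ is an isomorphism for $n\ge2$. Mod $p$ periodicity gives
$\pi_1X'=0$. So $\underline{X'}$ is the completion of $BSp(\Z)^+$, and the two
theorems apply again.

We now prove Theorem \ref{arith}. Take $R=\Z$. By \cite[Chapter VI]{Weibel},
for $k\geq1$ the group $\pi_{2k-1}X$ is $\Z_p$ if $k$ is odd, $\Z/pk$ if
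$(p-1)\mid k$, and zero otherwise. The group $\pi_{2k}X$ is the finite group
$H^2(\Z[1/p];\Z_p(k+1))$.

The Galois module $\Z/pk(k)$ becomes trivial over $\Q(\zeta_p)$. That field
has one prime above $p$, which is principal, so
$H^2(\Z[\zeta_p,1/p];\Z/pk(1))=\mathrm{Cl}/pk$, where $\mathrm{Cl}$ is the
$p$-part of its class group. Hence $\pi_{2k}X/pk$ is the
$\omega^{-k}$-eigenspace of $\mathrm{Cl}/pk$, with $\omega$ the
Teichm\"uller character. This shows that $\pi_{2k}X=0$ if $(p-1)\mid k$.
With the hypothesis of the theorem, it also shows that
\begin{equation}\label{exponent}
p\cdot\pi_{2k}X=0\qquad\text{when }p\mid k.
\end{equation}
The recursions respect the class of $k$ mod $p-1$, and the formula for
$o^r_k$ is additive. So we can treat three contributions separately.

\emph{The free summands.} Each $\Z_p$ in odd degree adds $1$ to $o_k$ and
nothing to $M$. These give $\Lambda(z_1,z_5,z_9,\dots)$ on every page. The
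class $z_1$ belongs to $B\pi_1X$.

\emph{The $k$ divisible by $p-1$.} Here $Q_k=0$, so $N^r_k=0$. The map
$\partial\colon M_k\to P_k=\Z/pk$ is an isomorphism, $F$ is injective, and
$V$ is onto. Induction in \eqref{Zrec} gives $Z^r_k=p^{r-1}M_k$. If $p^n$
exactly divides $k$, then
\[
\ell(Z^r_k)=\max(0,n+2-r),\qquad c^r_k=\min(r-1,n+1).
\]
The contribution to $o^r_k$ is $1-(c^r_k-c^r_{k/p})$. This is $1$ if
$p^{r-1}\mid k$ and $0$ otherwise. So we get the Poincar\'e series of a free
algebra on generators of degrees $2kp^{r-1}$ and $2kp^{r-1}-1$, one pair for
each $k$ divisible by $p-1$. That is the $r$th Bockstein page of
$\bigotimes\mathcal A(k)$.

\emph{The other $k$.} Here $P_k$ is torsion free, so $\partial=0$ and
$Z^r_k=M_k$. By \eqref{exponent}, $M_k=\pi_{2k}X/p$, every map
$V\colon M_{pk}\to M_k$ is an isomorphism, and $F=0$. For $p\nmid k$, the
group $N^r_k$ is the image of $(\pi_{2k}X)[p^{r-1}]$. For $p\mid k$,
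\eqref{Nrec} becomes $N^{r+1}_k=V^{-1}N^r_{k/p}$.

Take a summand $\Z/p^s$ of $\pi_{2k}X$ with $p\nmid k$, and put
$e=\max(0,r-s)$. It adds $1$ to $\ell(M_{p^ik})$ for every $i\ge 0$, and it
adds $1$ to $b^r_{p^ik}$ exactly when $i<e$. It also adds $1$ to $o_{k+1}$.
By \eqref{exponent}, the groups $\pi_{2p^ik}X$ with $i>0$ add nothing to
$o_{p^ik+1}$. The net effect on the odd generators of $E^r$ is a single one,
in degree $2p^ek+1$. So the summand contributes the Poincar\'e series of
\[
\Gamma[\gamma_{p^e}(y)]\otimes\Lambda\bigl(x\,\gamma_{p^e-1}(y)\bigr).
\]
This is the $r$th Bockstein page of the corresponding factor of
$\mathcal B(k)$, since $d(x\gamma_{i-1}(y))=p^si\,\gamma_i(y)$.

Thus $SL(\Z)$ and the first algebra of Theorem \ref{arith} have the same
series $f_r$ for all $r$. By Remark \ref{series} they have isomorphic
homology.

For $X'$ the free summands in odd degree are absent, and so are the groups
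$\pi_{2k}X$ with $k$ even. The second contribution is unchanged. For $k$ odd
the data $Q_k\to M_k$ are the sum of those for $X$ and those for $KU$, and
$P_k=0$. The summand from $KU$ has $Z^r=M$ and $N^r=0$. It gives a
polynomial algebra on every page, with one generator in each degree $2k$,
$k$ odd. This is the second formula.

Finally, \eqref{exponent} concerns only $k\ge p$, and these $k$ have no
effect on the series through degree $2p-2$. This proves the last sentence
of Theorem \ref{arith}.

\end{document}
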